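\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}\newcommand{\cD}{\mathcal D}
\newcommand{\Movbar}{\overline{\operatorname{Mov}}}
\DeclareMathOperator{\Mon}{Mon}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pos}{Pos}\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\disc}{disc}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Or}{O}

\title[Uniform bounds for minimal models]{Uniform bounds for the number of minimal models of symplectic varieties}
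\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of minimal models of a projective $\Q$-factorial terminal primitive symplectic variety with $b_2\geq5$ is bounded in terms of its deformation class. The same holds for small modifications of varieties with arbitrary symplectic singularities. For projective manifolds with trivial first Chern class whose Beauville--Bogomolov factors are tori or irreducible symplectic with $b_2\geq 5$, we obtain a bound that depends only on the dimension. The proof uses the spectral gap of congruence hyperbolic manifolds to count the orbits of the monodromy group on the chambers of the positive cone.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A minimal model is rarely unique in dimension at least three. For varieties of general type there are finitely many \cite{BCHM}, and their number stays bounded in families \cite{MST}. A variety with trivial canonical class may admit infinitely many flops, and the Morrison--Kawamata cone conjecture \cite{Kaw} predicts that they lead to finitely many varieties up to isomorphism.

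For irreducible symplectic manifolds with $b_2\geq5$ this prediction was confirmed by Markman \cite{Mar}, Markman--Yoshioka \cite{MY} and Amerik--Verbitsky \cite{AV17,AV20}. Lehn, Mongardi and Pacienza \cite{LMP} extended it to $\Q$-factorial terminal primitive symplectic varieties. These proofs cut a fundamental domain in the movable cone into finitely many pieces. The domain depends on the Picard lattice, and a single projective family usually contains Picard lattices of arbitrarily large discriminant. The argument therefore leaves the following problem open.

\begin{question}\label{question}
Is the number of minimal models of a $K$-trivial variety bounded under deformation? Is it bounded in terms of the dimension?
\end{question}

We answer the first question for primitive symplectic varieties, allowing arbitrary singularities. A \emph{small model} of a normal projective variety $Y$ is a normal projective variety $Y'$ admitting a birational map $Y\dashrightarrow Y'$ which is an isomorphism in codimension one and identifies the $\Q$-Cartier divisors of $Y$ with those of $Y'$. If $Y$ is $\Q$-factorial, terminal and $K$-trivial, its small models are exactly its minimal models.

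Let $\cD$ be a locally trivial deformation class of $\Q$-factorial terminal primitive symplectic varieties with $b_2\geq5$. A projective primitive symplectic variety is \emph{of type $\cD$} if it has a $\Q$-factorial terminalization in $\cD$.

\begin{theorem}\label{thm:main}
There is a constant $C(\cD)$ such that every projective primitive symplectic variety of type $\cD$ has at most $C(\cD)$ small models up to isomorphism. In particular, every projective member of $\cD$ has at most $C(\cD)$ minimal models.
\end{theorem}

Irreducible symplectic manifolds with $b_2\geq5$ form finitely many deformation classes in each dimension \cite[Corollary 1.3]{EM}, as a consequence of the SYZ theorem and \cite{EFGMS}. Together with equivariant and non-projective forms of our argument, this answers the second question for a large class of manifolds.

\begin{theorem}\label{thm:dimension}
For every $n$ there is a constant $C(n)$ with the following properties.
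\begin{enumerate}
\item Let $X$ be a projective $n$-dimensional manifold with $K_X\equiv0$. Assume that every simply connected Beauville--Bogomolov factor of $X$ of Picard number at least two is irreducible symplectic with $b_2\geq5$. Then $X$ has at most $C(n)$ minimal models up to isomorphism.
\item An irreducible symplectic manifold of dimension $n$ with $b_2\geq5$, projective or not, is bimeromorphic to at most $C(n)$ irreducible symplectic manifolds up to isomorphism.
\end{enumerate}
\end{theorem}

No polarization is fixed here, and the manifolds in question do not form a bounded family. Since Debarre's example \cite{Deb} it has been known that the second cohomology does not determine an irreducible symplectic manifold. The ambiguity turns out to be uniformly bounded.

\begin{corollary}\label{cor:torelli}
Among irreducible symplectic manifolds of dimension $n$ with $b_2\geq5$, the number of isomorphism classes whose second cohomology is Hodge isometric to a given one is bounded in terms of $n$.
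\end{corollary}

We do not settle Question \ref{question} in general. Strict Calabi--Yau factors of higher Picard number are beyond our method, which needs an arithmetic monodromy group. The hypothesis $b_2\geq5$ enters through the results of \cite{LMP} and through the congruence subgroup property.

The main step is to show that large Picard lattices, which have large fundamental domains, produce no further models at all.

\begin{theorem}\label{thm:unique}
Let $Y$ be a projective primitive symplectic variety of type $\cD$ and Picard number at least three. If the absolute value of the discriminant of its Picard lattice exceeds a constant depending only on $\cD$, then every small model of $Y$ is isomorphic to $Y$.
\end{theorem}

This fails in Picard number two, see Example \ref{ex:two}, and that case needs a separate argument.

To prove Theorem \ref{thm:unique}, we view the positive cone as a hyperbolic space divided into chambers by walls. When the discriminant is large, the lattice vectors that are short at a given point lie in a hyperplane. We deduce that each chamber contains a region which a long random step is unlikely to leave. The spectral gap of the quotient by the monodromy group allows only one such region.

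Spectral gaps were used to bound arithmetic reflection groups by Long--Maclachlan--Reid \cite{LMR} and Agol--Belolipetsky--Storm--Whyte \cite{ABSW}. Douba and Vargas Pallete \cite{DV} proved a related non-separation result for fixed hypersurfaces of reflections of congruence manifolds. Our walls need not be reflective and may cross each other. Following short lattice vectors along a random walk is an idea of Eskin and Margulis \cite{EsM}. In the symplectic setting, Amerik, Soldatenkov and Verbitsky \cite{ASV} showed that finite birational automorphism groups occur for only finitely many Picard lattices of rank at least three.

\subsection*{Notation and conventions}
We work over $\mathbb C$. A lattice carries an integral symmetric bilinear form $q(\cdot,\cdot)$, and $q(v)=q(v,v)$. It is \emph{hyperbolic} if its signature is $(1,r-1)$ with $r\geq1$. For a hyperbolic lattice $L$ we fix a component $\Pos(L)$ of $\{q>0\}\subset L_\R$ and write $\Or^+(L)$ for its stabilizer in $\Or(L)$.

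\section{Symplectic varieties}\label{sec:symplectic}

\subsection{Primitive symplectic varieties}
A \emph{primitive symplectic variety} is a normal compact K\"ahler variety $X$ with rational singularities and $H^1(X,\mathcal O_X)=0$, such that $H^0(X^{\rm reg},\Omega^2)$ is spanned by a symplectic form. The torsion free part $\Lambda$ of $H^2(X,\Z)$ carries the Beauville--Bogomolov--Fujiki form $q$, of signature $(3,b_2-3)$, which we scale to be integral and primitive. The Fujiki relation says that $\int_Xa^{\dim X}$ is a fixed positive multiple of $q(a)^{\dim X/2}$. We refer to \cite{BL} for these facts.

Fix a class $\cD$ as in the introduction. Its locally trivial monodromy group $\Mon\subset\Or(\Lambda)$ has finite index \cite[Theorem 8.2]{BL}. We denote this index by $m$.

\subsection{Cones and walls}
For projective $X\in\cD$ the lattice $\NS(X)\subset\Lambda$ is hyperbolic, and $\Pos(X)$ denotes its positive cone containing the ample classes. Every minimal model $X'$ of $X$ lies in $\cD$, and a birational map $X\dashrightarrow X'$ induces a Hodge isometry which is a parallel transport operator \cite[Theorem 6.16]{BL}, \cite[Theorem 4.2]{LMP}. We use it to regard $\Amp(X')$ as a subset of $\Pos(X)$.

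\begin{theorem}[\cite{LMP}]\label{thm:LMP}
There is an integer $N_0=N_0(\cD)\geq1$ such that the following hold for every projective $X\in\cD$.
\begin{enumerate}
\item Classes in $\Pos(X)$ are big. The closed movable cone $\Movbar(X)$ is the closure of the union of the cones $\Amp(X')$.
\item The group of Hodge isometries in $\Mon$ is the semidirect product of a normal reflection subgroup $W$ and the image of $\Bir(X)$. The set $\Movbar(X)\cap\Pos(X)$ is a closed chamber for $W$.
\item If a nef class in $\Pos(X)$ vanishes on an extremal ray of the closed cone of curves, then this ray is spanned by $q(w,\cdot)$ for some $w\in\NS(X)$ with $-N_0\leq q(w)<0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1) see \cite[Lemma 4.7, Proposition 5.8]{LMP}, and for (2) see \cite[Theorem 5.12, Lemma 6.2]{LMP}. In (3), write the nef class as the sum of an ample class and an effective $\R$-divisor $E$. The ray is negative for the klt pair $(X,\varepsilon E)$, so it has a birational contraction of relative Picard number one. Its dual is spanned by a wall divisor \cite[Proposition 7.2]{LMP}, and primitive wall divisors have bounded square \cite[Proposition 7.7]{LMP}.
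\end{proof}

We will use that a closed chamber of a discrete reflection group meets every orbit exactly once \cite[Chapter 5]{VS}.

For a rational class $a\in\Movbar(X)\cap\Pos(X)$, let $X(a)$ be the $\Proj$ of the section ring of a line bundle whose class is a positive multiple of $a$. It comes with a birational map from $X$.

\begin{lemma}\label{lem:signs}
Let $a,a'\in\Pos(X)$ be rational, with $a\in\Movbar(X)$. Suppose that $q(w,a)$ and $q(w,a')$ have the same sign, in $\{-,0,+\}$, for every $w\in\NS(X)$ with $-N_0\leq q(w)<0$. Then $a'\in\Movbar(X)$, and the natural map $X(a)\dashrightarrow X(a')$ is an isomorphism.
\end{lemma}

\begin{proof}
The hyperplanes $w^\perp$ form a locally finite arrangement in $\Pos(X)$. By Theorem \ref{thm:LMP}(3) it contains the boundary in $\Pos(X)$ of each $\Amp(X')$. So a component of its complement that meets $\Amp(X')$ is contained in $\Amp(X')$. By Theorem \ref{thm:LMP}(1) and local finiteness, $a$ lies in the closure of such a component, and by hypothesis so does $a'$.

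Both classes are therefore nef and big on $X'$, hence semiample. By Theorem \ref{thm:LMP}(3) they vanish on the same extremal rays. They thus define the same contraction of $X'$.
\end{proof}

\section{Chambers of hyperbolic lattices}\label{sec:chambers}

Let $L$ be a hyperbolic lattice of rank $r$, and let $N\geq1$. An \emph{$N$-wall} is a hyperplane $v^\perp$ with $v\in L$ and $-N\leq q(v)<0$. An \emph{$N$-chamber} is a connected component of the complement of the $N$-walls in $\Pos(L)$. We identify chambers with their traces on the hyperbolic space $\HH=\{x\in\Pos(L):q(x)=1\}$.

In this section $r\geq3$. A subgroup of $\Or^+(L)$ is \emph{of congruence type} if it contains the image of a congruence subgroup of $\Spin(L_\Q)$.

\begin{theorem}\label{thm:lattice}
There is a constant $c_r$, depending only on $r$, with the following property. If $|\disc L|>(c_rN)^r$, then every subgroup of $\Or^+(L)$ of congruence type acts transitively on the $N$-chambers.
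\end{theorem}

We need the uniform spectral gap for these groups. For $r=3$ it follows from Selberg's theorem and the Jacquet--Langlands correspondence. The general case follows by the restriction principle of Burger and Sarnak \cite{BS}. See also \cite[Theorem 3.1]{Clo}, and \cite{Lev} for the independence of the rational structure.

\begin{theorem}\label{thm:gap}
There is $\tau_r>0$ such that, for every hyperbolic lattice $L$ of rank $r$ and every $\Gamma\subset\Or^+(L)$ of congruence type, the spectrum of the Laplacian on the orthogonal complement of the constants in $L^2(\Gamma\backslash\HH)$ lies in $[\tau_r,\infty)$.
\end{theorem}

\subsection{Short vectors}
A point $x\in\HH$ defines a Euclidean norm on $L_\R$ by
\[
\|v\|_x^2=2q(v,x)^2-q(v).
\]
It satisfies $\|v\|_x^2\geq|q(v)|$, and $L$ has covolume $|\disc L|^{1/2}$ for it. Hadamard's inequality gives:
\begin{equation}\label{eq:hyperplane}
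\text{if } |\disc L|>T^{2r},\text{ then }\{v\in L:\|v\|_x\leq T\}\text{ lies in a hyperplane.}
\end{equation}

Let $S_x=\{\theta\in x^\perp:q(\theta)=-1\}$, with its rotation invariant probability measure. For $\theta\in S_x$ put
\[
y_s=x\cosh s+\theta\sinh s,\qquad \xi_\pm=(x\pm\theta)/\sqrt2 .
\]
Then $y_s$ is the geodesic from $x$ in the direction $\theta$. Write $v=\alpha\xi_++\beta\xi_-+z$ with $z$ orthogonal to $x$ and $\theta$. We have $q(v)=2\alpha\beta-\|z\|_x^2$ and $\sqrt2\,q(v,y_s)=\alpha e^{-s}+\beta e^s$. Hence
\begin{equation}\label{eq:flow}
\|v\|_{y_s}^2=\alpha^2e^{-2s}+\beta^2e^{2s}+\|z\|_x^2 .
\end{equation}
In particular, norms change by a factor of at most $e^s$ over a distance $s$.

For $\ell>0$, let $\omega(\ell)$ be the supremum, over intervals $I$ of length $\ell$, of the measure of the set of points of the unit sphere $S^{r-2}$ whose first coordinate lies in $I$. Since $r\geq3$, we have $\omega(\ell)\to0$ as $\ell\to0$.

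\begin{lemma}\label{lem:band}
Let $\lambda$ be a linear form on $L_\R$ of norm one for $\|\cdot\|_x$, and let $0<\eta<1/4$. The set of $\theta\in S_x$ with $|\lambda(\xi_+)|\leq\eta$ has measure at most $\omega(6\eta)$. The same holds for $\xi_-$.
\end{lemma}

\begin{proof}
Let $b$ be the norm of $\lambda|_{x^\perp}$, so that $\lambda(x)^2+b^2=1$. If $b\leq1/2$, then $|\lambda(\xi_\pm)|\geq(\sqrt3-1)/(2\sqrt2)>1/4$ and the set is empty. Otherwise the condition confines $\lambda(\theta)/b$ to an interval of length $2\sqrt2\,\eta/b<6\eta$.
\end{proof}

Choose $\delta\in(0,1/4)$ and then $R_0>\log4$, both depending only on $r$, such that
\begin{equation}\label{eq:constants}
\omega(6\delta)\leq\tfrac1{16},\qquad (4/\delta+1)^r\,\omega(6e^{-R_0})\leq\tfrac1{16}.
\end{equation}
Put $A=2\sqrt N/\delta$. We call $x\in\HH$ \emph{free} if $\|v\|_x>A$ for all nonzero $v\in L$. The free points form an open $\Or^+(L)$-invariant set. It avoids the $N$-walls, because $\|v\|_x^2=-q(v)$ when $x\in v^\perp$.

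\begin{lemma}\label{lem:exists}
If $|\disc L|>(8A)^{2r}$, then every $N$-chamber contains a free point.
\end{lemma}

\begin{proof}
Put $\mathcal V=\{v\in L\setminus\{0\}:|q(v)|\leq A^2\}$. If $\mathcal V$ is empty, every point is free. Otherwise let
\[
h(x)=\min_{v\in\mathcal V}|q(v,x)|.
\]
The minimum exists, since a bound on $|q(v,x)|$ bounds $\|v\|_x$ for $v\in\mathcal V$. If $h(x)>A$, then $x$ is free. Indeed $\|v\|_x^2>2A^2-A^2$ for $v\in\mathcal V$, and $\|v\|^2_x\geq|q(v)|>A^2$ for the other nonzero vectors.

A given chamber $C$ contains a point $x$ with $h(x)>0$, because $\mathcal V$ is countable. We construct $y\in C$ such that $h(y)\geq2h(x)$ or $h(y)>A$. Repeating this finitely many times proves the lemma.

By \eqref{eq:hyperplane}, the lattice vectors with $\|v\|_x\leq8A$ lie in a hyperplane $M=u^\perp$, where $0\neq u\in L_\R$. Choose the sign of $u$ so that $q(u,x)\leq0$. The ray $x+\kappa u$, $\kappa\geq0$, leaves $\Pos(L)$. This is clear if $q(u,x)=0$, since then $q(u)<0$. If $q(u,x)<0$, the ray meets $x^\perp$. Let $\kappa$ be the first value with $q(x+\kappa u)=1/4$, and set $y=2(x+\kappa u)\in\HH$. Since $q(x,y)\leq2$, the distance from $x$ to $y$ is less than $\log4$.

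Let $v\in\mathcal V$. If $v\in M$, then $q(v,\cdot)$ is constant on the ray. So $v^\perp$ does not meet the geodesic segment $[x,y]$, and $q(v,y)=2q(v,x)$. If $v\notin M$, then $\|v\|_x>8A$, and so $\|v\|_p>2A$ at every point $p\in[x,y]$. It follows that
\[
2q(v,p)^2=\|v\|_p^2+q(v)>3A^2.
\]
Again $v^\perp$ misses the segment, and $|q(v,y)|>A$. As $N\leq A^2$, the segment meets no $N$-wall. Thus $y\in C$, and $y$ has the required property.
\end{proof}

\subsection{A random step}
\begin{lemma}\label{lem:step}
Let $R\geq R_0$ and suppose that $|\disc L|>(Ae^R)^{2r}$. Let $x$ be free. For a set of $\theta\in S_x$ of measure at least $7/8$, the point $y_R$ is free and lies in the $N$-chamber of $x$.
\end{lemma}

\begin{proof}
By \eqref{eq:hyperplane} there is a linear form $\lambda$ of norm one which vanishes on all $v\in L$ with $\|v\|_x\leq Ae^R$. By Lemma \ref{lem:band} and \eqref{eq:constants}, we may discard a set of directions of measure at most $1/16$ and assume that $|\lambda(\xi_+)|>\delta$.

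Suppose that $v\in L$ satisfies $\|v\|_{y_s}\leq A$ for some $s\in[0,R]$. Then $\|v\|_x\leq Ae^R$, so $\lambda(v)=0$. In the notation of \eqref{eq:flow}, this gives
\[
\delta|\alpha|\leq|\lambda(\beta\xi_-+z)|\leq(\beta^2+\|z\|_x^2)^{1/2}\leq\|v\|_{y_s}.
\]
Consequently
\begin{equation}\label{eq:back}
\|v\|_x\leq\frac2\delta\,\|v\|_{y_s}.
\end{equation}

If $y_s$ lay on an $N$-wall $v^\perp$, we would have $\|v\|_{y_s}\leq\sqrt N$. Then \eqref{eq:back} would give $\|v\|_x\leq A$, although $x$ is free. So $y_R$ lies in the chamber of $x$.

If $y_R$ is not free, there is a nonzero $v\in L$ with $\|v\|_{y_R}\leq A$, and $\|v\|_x\leq2A/\delta$ by \eqref{eq:back}. Distinct lattice vectors are at distance more than $A$ for $\|\cdot\|_x$. Comparing volumes of balls, we find at most $(4/\delta+1)^r$ candidates for $v$, and the set of candidates does not depend on $\theta$.

Fix one candidate $v$. By \eqref{eq:flow}, the inequality $\|v\|_{y_R}\leq A$ forces
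\[
|\beta|\leq Ae^{-R}\leq e^{-R}\|v\|_x.
\]
Here $\beta$ is the Euclidean scalar product of $v$ with $\xi_-$. By Lemma \ref{lem:band}, this happens on a set of directions of measure at most $\omega(6e^{-R})$. Summing over the candidates and using \eqref{eq:constants}, we discard a further set of measure at most $1/16$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Let $P_t$ be the heat operator of $\HH$. The value $P_tf(x)$ is an average of the means of $f$ over the spheres centred at $x$, for a probability measure $\nu_t$ on the radii which does not depend on $x$. The $\nu_t$-measure of any bounded interval tends to zero as $t\to\infty$. Choose $t$ and then $R_1\geq\max(R_0,\log 8)$, depending only on $r$, such that
\[
e^{-\tau_rt}\leq\tfrac18,\qquad \nu_t([R_0,R_1])\geq\tfrac78 .
\]
Set $c_r=4e^{2R_1}/\delta^2$. The hypothesis then reads $|\disc L|>(Ae^{R_1})^{2r}$. So Lemma \ref{lem:exists} applies, and Lemma \ref{lem:step} applies for all $R\in[R_0,R_1]$.

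Let $\Gamma$ be of congruence type, and normalize the measure of $\Gamma\backslash\HH$ to have total mass one. The free points in the chambers of one $\Gamma$-orbit define an open subset of $\Gamma\backslash\HH$, which is nonempty by Lemma \ref{lem:exists}. Different orbits give disjoint subsets. If there were two orbits, one of these subsets would have measure $\mu\in(0,1/2]$. Let $f$ be its characteristic function.

By Lemma \ref{lem:step}, $P_tf\geq(7/8)^2$ wherever $f=1$. On the other hand, Theorem \ref{thm:gap} applies to $f-\mu$. Together they give
\[
\tfrac{49}{64}\,\mu\leq\langle P_tf,f\rangle\leq\mu^2+\tfrac18\|f-\mu\|^2\leq\tfrac58\,\mu ,
\]
which is a contradiction.
\end{proof}

\section{Monodromy and chambers}\label{sec:monodromy}

We return to the class $\cD$. For a primitive hyperbolic sublattice $L\subset\Lambda$, let $\Gamma_L$ be the group of elements of $\Mon$ that act trivially on $L^\perp$ and preserve $\Pos(L)$. We regard it as a subgroup of $\Or^+(L)$.

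\begin{lemma}\label{lem:congruence}
\leavevmode
\begin{enumerate}
\item Let $\widetilde{\Or}{}^+(L)$ be the kernel of the action of $\Or^+(L)$ on $L^*/L$. Then $\Gamma_L\cap\widetilde{\Or}{}^+(L)$ has index at most $m$ in $\widetilde{\Or}{}^+(L)$.
\item If $L$ has rank at least three, then $\Gamma_L$ is of congruence type.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The orthogonal projection to $L_\Q$ maps $\Lambda$ into $L^*$. Hence an element of $\widetilde{\Or}{}^+(L)$, extended by the identity on $L^\perp$, preserves $\Lambda$. Now intersect with $\Mon$.

(2) We use the congruence subgroup property in the following form. If a nondegenerate rational quadratic space has dimension at least five and real Witt index at least two, then every arithmetic subgroup of its spin group contains a congruence subgroup. See \cite{Kne} for dimension at least eight. In general the space is isotropic, the congruence kernel is central by \cite{Rag}, and it is trivial by \cite{PR}.

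This applies to $\Lambda_\Q$, since $b_2\geq5$. So the preimage of $\Mon$ in $\Spin(\Lambda_\Q)$ contains a congruence subgroup. Its intersection with $\Spin(L_\Q)$ is a congruence subgroup of the latter. It acts trivially on $L^\perp$, and it preserves $\Pos(L)$ because $\Spin(L_\R)$ is connected.
\end{proof}

\begin{theorem}\label{thm:orbits}
For every $N\geq1$ there is a constant $B(\cD,N)$ such that, for every primitive hyperbolic sublattice $L\subset\Lambda$, the group $\Gamma_L$ has at most $B(\cD,N)$ orbits on the $N$-chambers of $L$.
\end{theorem}

\begin{proof}
Let $r\leq b_2$ be the rank of $L$. For $r=1$ there is only one chamber.

\emph{Rank at least three.} If $|\disc L|>(c_rN)^r$, there is one orbit, by Theorem \ref{thm:lattice} and Lemma \ref{lem:congruence}(2). The other lattices fall into finitely many isometry classes. By Lemma \ref{lem:congruence}(1), the index of $\Gamma_L$ in $\Or^+(L)$ is bounded for these. It remains to see that $\Or^+(L)$ has finitely many orbits of chambers. By reduction theory, the translates of one rational polyhedral cone $\Pi\subset\overline{\Pos(L)}$ cover $\Pos(L)$. Only finitely many $N$-walls meet $\Pi\cap\Pos(L)$ by \cite[Proposition 3.4]{MY}, so $\Pi$ meets finitely many chambers.

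\emph{Rank two.} We may assume that there is an $N$-wall. The walls form a discrete subset of the line $\HH$. Every chamber is adjacent to a wall, and every wall to two chambers, so it suffices to bound the number of orbits of walls.

Let $v\in L$ be primitive with $q(v)=-a$, where $1\leq a\leq N$. It extends to a basis $v,v'$ with $0\leq q(v,v')<a$, and then $q(v')$ is determined by $\disc L$. Such vectors therefore form at most $a$ orbits under $\Or(L)=\pm\Or^+(L)$. Hence $\Or^+(L)$ has at most $N^2$ orbits of walls. By Lemma \ref{lem:congruence}(1), it remains to bound the index of $\widetilde{\Or}{}^+(L)$ in $\Or^+(L)$.

Write $L=\Z^2$ with Gram matrix $M$, so that $L^*=M^{-1}\Z^2$. Let $c$ be the greatest common divisor of the entries of $M$. Since there is a wall, $c\leq N$. For $g\in\Or(L)$ the matrix $M(g-g^{-1})$ is skew-symmetric. It is therefore $kJ$, with $k\in\Z$ and $J$ the standard symplectic matrix. As $kM^{-1}J=g-g^{-1}$ is integral, $\det M$ divides $kc$. Moreover
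\[
(g-g^{-1})M^{-1}=kM^{-1}JM^{-1}=\frac{k}{\det M}\,J .
\]
It follows that $c(g^2-1)L^*\subset L$. If in addition $g\equiv1\pmod c$, then $1+g^2+\dots+g^{2(c-1)}$ is divisible by $c$, and so $(g^{2c}-1)L^*\subset L$.

Thus every element of $\Or^+(L)$ has a positive power of exponent at most $2c^5$ in $\widetilde{\Or}{}^+(L)$. The elements of determinant one form a cyclic subgroup of index at most two in $\Or^+(L)$. The index of $\widetilde{\Or}{}^+(L)$ is therefore at most $4N^5$.
\end{proof}

\section{Proof of the uniform bound}\label{sec:proof}

Let $X\in\cD$ be projective, and let $L\subset\NS(X)$ be a primitive hyperbolic sublattice, with $\Pos(L)\subset\Pos(X)$. The elements of $\Gamma_L$ fix the symplectic form, so they are Hodge isometries. Write $v_L$ for the orthogonal projection of $v\in\NS(X)$ to $L_\Q$. We say that $L$ has \emph{denominator at most $e$} if there is a positive integer $e'\leq e$ with $e'v_L\in L$ for all $v\in\NS(X)$.

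\begin{proposition}\label{prop:models}
Suppose that $L$ has denominator at most $e$, and put $N=e^2N_0$. Let $a,a'\in L_\Q\cap\Movbar(X)$ lie in $N$-chambers $C,C'$ of $L$.
\begin{enumerate}
\item Every rational point of $C$ lies in $\Movbar(X)$. If $C=C'$, the natural map $X(a)\dashrightarrow X(a')$ is an isomorphism.
\item Suppose that $g(C)=C'$ with $g\in\Gamma_L$. Write $g=wh$ with $w\in W$ and $h$ in the image of $\Bir(X)$. Then $h(a)=g(a)$, and $X(a)\cong X(a')$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $v\in\NS(X)$ satisfy $-N_0\leq q(v)<0$. The orthogonal complement of $L$ in $\NS(X)$ is negative definite, so $q(v_L)\geq q(v)$. If $q(v_L)\geq0$, then $q(v,\cdot)$ has constant sign on $\Pos(L)$. Otherwise $e'v_L$ defines an $N$-wall of $L$. In both cases the sign of $q(v,\cdot)$ is constant on $C$, and Lemma \ref{lem:signs} applies.

(2) By (1), the class $g(a)\in C'$ lies in $\Movbar(X)$. So does $h(a)$, since birational maps preserve the movable cone. These two classes are $W$-equivalent and lie in the same closed chamber of $W$, so they are equal. Therefore $X(a)\cong X(h(a))\cong X(a')$, the last isomorphism by (1).
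\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:unique}]
Let $\pi\colon X\to Y$ be a $\Q$-factorial terminalization with $X\in\cD$. By the Picard lattice of $Y$ we mean $L=\pi^*\Pic(Y)_\Q\cap\Lambda$. It is primitive and hyperbolic.

We first bound its denominator. By the relative base-point-free theorem, $L_\Q$ is the space of classes that vanish on the curves contracted by $\pi$. By Theorem \ref{thm:LMP}(3), its orthogonal complement in $\NS(X)_\Q$ has a basis $w_1,\dots,w_k\in\NS(X)$ with $-N_0\leq q(w_i)<0$. The absolute value $e'$ of their Gram determinant is at most $N_0^k$, by Hadamard's inequality. By Cramer's rule, $e'(v-v_L)$ is an integral combination of the $w_i$ for all $v\in\NS(X)$. So $L$ has denominator at most $e=N_0^{b_2}$. Put $N=e^2N_0$.

Now let $Y'$ be a small model of $Y$. It has trivial canonical class and the same discrepancies as $Y$. A $\Q$-factorial terminalization $\pi'\colon X'\to Y'$, which exists by \cite{BCHM}, is therefore a minimal model of $X$. The exceptional divisors $E_j$ of $\pi$ correspond to those of $\pi'$.

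Let $D'$ be an ample $\Q$-divisor on $Y'$, and let $D$ be its transform on $Y$. We claim that $\pi^*D$ and $\pi'^*D'$ have the same class in $\NS(X)_\Q$. Their difference $F$ is a combination of the $E_j$. By the Fujiki relation, each $E_j$ is orthogonal to the pullback of any ample class of $Y$ or $Y'$, hence to both $\pi^*D$ and $\pi'^*D'$. Thus $q(F)=0$. Since $F$ is also orthogonal to a class of positive square, its class is zero.

So $a=[\pi^*D]$ lies in $L_\Q\cap\Movbar(X)\cap\Pos(X)$, and $Y'\cong X(a)$. Ampleness is an open condition, and $\Pic(Y')_\Q\cong L_\Q$. We may therefore choose $D'$ so that $a$ lies in an $N$-chamber of $L$. By Proposition \ref{prop:models}, the $\Gamma_L$-orbit of this chamber determines $Y'$ up to isomorphism.

Theorem \ref{thm:orbits} now gives Theorem \ref{thm:main}, with $C(\cD)=B(\cD,N)$. If $L$ has rank $r\geq3$ and $|\disc L|>(c_rN)^r$, there is a single orbit, by Theorem \ref{thm:lattice} and Lemma \ref{lem:congruence}(2). As $Y$ is a small model of itself, Theorem \ref{thm:unique} follows.
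\end{proof}

\begin{example}\label{ex:two}
Let $d=k^2+k-1$ with $k$ a positive multiple of $4$, and let $S$ be a K3 surface of Picard number one and degree $2d$. The equation $x^2-4dy^2=5$ has the solution $(2k+1,1)$, so $S^{[2]}$ admits a flop \cite[Section 13]{BM}. The equation $x^2-dy^2=-1$ has no solution modulo $4$, so $\Bir(S^{[2]})$ is trivial \cite[Proposition 4.3]{DM}. Hence the flop is not isomorphic to $S^{[2]}$. The discriminants $4d$ are unbounded, so Theorem \ref{thm:unique} does not extend to Picard number two.
\end{example}

\section{From deformation classes to the dimension}\label{sec:dimension}

In this section \emph{bounded} means bounded in terms of $n$. By \cite[Corollary 1.3]{EM}, the irreducible symplectic manifolds of dimension at most $n$ with $b_2\geq5$ form finitely many classes $\cD$. So $b_2$, $m$ and $N_0$ are bounded. For such a manifold $Y$, the kernel $\Aut_0(Y)$ of $\Bir(Y)\to\Or(\Lambda)$ is a finite group of automorphisms, and it depends only on $\cD$ by \cite[Proposition 9.1]{Huy} and \cite[Theorem 2.1]{HT}. Finite subgroups of $\Or(\Lambda)$ have bounded order by Minkowski's theorem. Hence so do finite subgroups of $\Bir(Y)$.

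\subsection{Projective manifolds with trivial first Chern class}

\begin{proof}[Proof of Theorem \ref{thm:dimension}(1)]
By \cite{Bea} there is a finite \'etale Galois cover
\[
\widetilde X=T\times Y_1\times\dots\times Y_s\longrightarrow X,
\]
where $T$ is an abelian variety and the $Y_j$ are the simply connected irreducible factors. Its group $G$ acts diagonally on $T$ and $\prod Y_j$ and permutes the factors $Y_j$. Let $I$ be a set of representatives for the orbits of factors. For $i\in I$, let $G_i\subset\Aut(Y_i)$ be the image of the stabilizer of the factor $Y_i$, and put $L_i=\NS(Y_i)^{G_i}$. Then
\[
\NS(X)_\Q=\NS(T)_\Q^G\oplus\bigoplus_{i\in I}(L_i)_\Q .
\]
Let $I'\subset I$ index the factors of Picard number at least two. They are irreducible symplectic with $b_2\geq5$. For $i\in I'$, the lattice $L_i$ is primitive and hyperbolic. The projection to $(L_i)_\Q$ is the average over $G_i$, so the denominator of $L_i$ is at most $|G_i|$. We can thus fix a bounded $N$ for which Proposition \ref{prop:models} applies to every $L_i$ with $i\in I'$. Call an $N$-chamber of $L_i$ \emph{movable} if its rational points lie in $\Movbar(Y_i)$.

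\emph{Step 1: a minimal model is determined by a tuple of movable chambers.} A minimal model $X'$ is isomorphic to $X$ in codimension one. So $X'$ is the $\Proj$ of the section ring of the transform $D$ on $X$ of an ample divisor on $X'$. The pullback of $D$ to $\widetilde X$ is linearly equivalent to a sum $D_T+\sum D_j$ of pullbacks from the factors. By the K\"unneth formula each summand is big and movable. It is therefore ample on $T$ and on the factors of Picard number one.

The class of $D$ may be chosen in an open cone. So we can assume that $D_i$ lies in a movable $N$-chamber $C_i$ of $L_i$ for each $i\in I'$. Taking invariants in the section ring gives
\[
X'\cong\Bigl(T\times\prod_jY_j(D_j)\Bigr)\Big/G,
\]
where $Y_j(D_j)=Y_j$ in Picard number one. Suppose that two divisors give the same tuple $(C_i)_{i\in I'}$. By Proposition \ref{prop:models}(1), the natural birational map between the two products is an isomorphism. It is $G$-equivariant, so the two quotients are isomorphic.

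\emph{Step 2: only the orbits under centralizers matter.} Let $Z_i$ be the centralizer of $G_i$ in $\Bir(Y_i)$. An element $\phi\in Z_i$ defines a birational self-map of $\widetilde X$. It acts as $\gamma\phi\gamma^{-1}$ on the factor $\gamma(Y_i)$ for $\gamma\in G$, and trivially on the other factors. This map is well defined and commutes with $G$, so it descends to $X$. On $\NS(X)_\Q$ it acts through $\phi$ on $(L_i)_\Q$ and trivially on the other summands. Hence the isomorphism class of $X'$ depends only on the $Z_i$-orbits of the $C_i$.

\emph{Step 3: the number of these orbits is bounded.} Let $Z_i'\subset\Bir(Y_i)$ consist of the elements whose action on $\Lambda$ commutes with that of $G_i$. It normalizes the finite group $G_i\cdot\Aut_0(Y_i)$, whose order is bounded. So $Z_i$ has bounded index in $Z_i'$.

Suppose that $g\in\Gamma_{L_i}$ maps one movable chamber to another. The group $G_i$ is trivial on $L_i$ and $g$ is trivial on $L_i^\perp$, so $g$ commutes with $G_i$ on $\Lambda$. Write $g=wh$ as in Proposition \ref{prop:models}(2). Conjugation by $G_i$ preserves both factors of the semidirect product. By uniqueness of the decomposition, $h$ commutes with $G_i$, so $h$ comes from $Z_i'$. By Proposition \ref{prop:models}(2), $h$ maps the first chamber to the second.

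It now follows from Theorem \ref{thm:orbits} that $Z_i'$, and hence $Z_i$, has a bounded number of orbits of movable chambers. Since $|I'|\leq n$, the number of minimal models of $X$ is bounded.
\end{proof}

\subsection{Non-projective manifolds}

\begin{proof}[Proof of Theorem \ref{thm:dimension}(2)]
Let $X$ be irreducible symplectic with $b_2\geq5$. If $X$ is projective, so is every K\"ahler manifold bimeromorphic to it, and part (1) applies. Assume that $X$ is not projective. Then $\NS(X)$ is negative semidefinite by Huybrechts' projectivity criterion \cite{Huy}, and its radical has rank at most one.

Let $\mathcal P\subset H^{1,1}(X,\R)$ be the positive cone. By \cite{AV15,AV20} there is a bounded $N$ such that the K\"ahler cone of each bimeromorphic model is cut out in $\mathcal P$ by hyperplanes $v^\perp$ with $v\in\NS(X)$ and $-N\leq q(v)<0$. Consider the chambers of the arrangement of all these hyperplanes. A parallel transport Hodge isometry which maps a K\"ahler class to a K\"ahler class comes from an isomorphism \cite[Theorem 1.3]{Mar}. It therefore suffices to bound the number of orbits of chambers under the Hodge isometries in $\Mon$.

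The vectors $v$ above have at most $(2\sqrt N+1)^{b_2}$ images in the negative definite quotient of $\NS(X)$ by its radical. If the radical is zero, this bounds the number of hyperplanes, and we are done.

Otherwise let $e$ generate the radical, with $q(e,\cdot)>0$ on $\mathcal P$, and normalize $x\in\mathcal P$ by $q(e,x)=1$. Choose lifts $v_1,\dots,v_s$ of the images, such that $v_1,\dots,v_k$ is a maximal subset independent modulo $e$. The hyperplanes are given by $q(v_j,x)\in\Z$. So a chamber is determined by the integers $\lfloor q(v_j,x)\rfloor$.

All products $q(v_i,v_j)$ have absolute value at most $N$. By Cramer's rule,
\[
v_j=\sum_{l\leq k}c_{jl}v_l+t_je
\]
with bounded rational numbers $c_{jl}$. We choose the lifts $v_j$ for $j>k$ so that $0\leq t_j<1$.

For $u\in2(\Z v_1+\dots+\Z v_k)$, the Eichler transvection
\[
E_u(x)=x+q(x,e)u-q(x,u)e-\tfrac12q(u)q(x,e)e
\]
is an integral Hodge isometry, and $u\mapsto E_u$ is a homomorphism. Hence $E_{m!\,u}\in\Mon$. The transvection $E_u$ preserves the normalization and adds $q(v_j,u)$ to $q(v_j,x)$.

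The Gram matrix of $v_1,\dots,v_k$ is invertible and has bounded entries. Using these transvections, we can therefore make $q(v_1,x),\dots,q(v_k,x)$ bounded. Then all $q(v_j,x)$ are bounded, which leaves a bounded number of chambers.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torelli}]
There are finitely many deformation classes, so fix one, together with a connected component of its marked moduli space. Every manifold in the class has a marking in this component. The periods of the manifolds with the given Hodge structure lie in one $\Or(\Lambda)$-orbit, which is a union of at most $m$ orbits of $\Mon$. Manifolds with periods in the same $\Mon$-orbit are bimeromorphic \cite[Theorem 1.3]{Mar}. Theorem \ref{thm:dimension}(2) then gives at most $m\,C(n)$ isomorphism classes in this deformation class.
\end{proof}

\end{document}
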